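\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bh}{\mathbb{H}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\crr}{\mathcal{R}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Transportation over the Heisenberg group]{On the universality of the transportation metric over the Heisenberg group}
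\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bh$ be the three-dimensional Heisenberg group with its Carnot--Carath\'eodory metric, and let $\cf(\bh)$ be its Lipschitz-free space, also called its transportation cost space. We decide whether $\cf(\bh)$ has finite cotype. This is the Heisenberg case of a problem that Bourgain posed in 1986 for the plane. We prove the following:
\begin{itemize}
\item Every finite-dimensional normed space is almost isometric to an almost contractively complemented subspace of $\cf(\bh)$. Hence $\cf(\bh)$ has no finite cotype, and every finite metric space embeds into the Wasserstein space $W_1(\bh)$ with distortion arbitrarily close to one.
\item The last two conclusions hold for every non-abelian Carnot group, and for every finitely generated virtually nilpotent group that is not virtually abelian.
\item The spaces of Lipschitz functions on all these groups are isomorphic to one another and fail the approximation property. For the discrete groups, the Lipschitz-free spaces are isomorphic to one another as well.
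\end{itemize}
The proof makes transport along prescribed horizontal lines almost free, one direction at a time, by letting flows at many scales share the same lines.
\end{abstract}
\maketitle
\tableofcontents

\section*{Notation}
\noindent\begin{tabular}{c p{0.78\textwidth}}
$\bh$ & The set $\br^3$ with $(x,y,z)(x',y',z'):=(x+x',y+y',z+z'+xy')$.\\
$X,Y$ & The left-invariant vector fields $X:=\partial_x$ and $Y:=\partial_y+x\partial_z$. The metric of $\bh$ is the Carnot--Carath\'eodory metric in which they are orthonormal.\\
$\cf(M)$ & The completion of the finitely supported real measures of total mass zero on a metric space $M$, in the norm $\norm{\mu}:=\sup\{\int f\dd\mu:\Lip(f)\leq1\}$.\\
$\Lip_0(M)$ & The dual of $\cf(M)$: the real Lipschitz functions that vanish at a base point.\\
$W_1(M)$ & The probability measures on $M$ with finite first moment, with the $1$-Wasserstein metric.\\
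$C_1$ & Johnson's space $(\sum_n E_n)_{\ell_1}$, where $(E_n)$ is Banach--Mazur dense among the finite-dimensional normed spaces and repeats each of its terms infinitely often.\\
$g_\#$ & The push-forward under a map $g$.
\end{tabular}
\smallskip

A space $E$ is a \emph{$C$-factor} of a Banach space $Z$ if there are linear maps $T:E\to Z$ and $U:Z\to E$ with $UT=I$ and $\norm{T}\norm{U}\leq C$. Then $E$ is $C$-isomorphic to a $C$-complemented subspace of $Z$.

Carnot groups carry a Carnot--Carath\'eodory metric, and finitely generated groups carry a word metric. All Banach spaces are real.

\section{Introduction}

A metric space is \emph{universal} if all finite metric spaces embed into it with uniformly bounded distortion. The Wasserstein space $W_1(M)$ is universal exactly when $\cf(M)$ has no finite cotype, that is, when $\cf(M)$ contains the spaces $\ell_\infty^n$ uniformly (see the discussion in \cite{ANN}).

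Bourgain \cite{Bou} proved that $W_1(\ell_1)$ is universal, and he asked what happens over the plane. His example uses subsets of growing dimension. The underlying problem is whether universality can occur over a space of fixed finite dimension. Andoni, Naor, and Neiman \cite{ANN} discuss it for $\br^k$ and describe its history. We know of no doubling space for which universality has been established in the literature. The available results on related spaces, recalled in Subsection \ref{sub:s1}, point in both directions.

In this article we solve the problem for the Heisenberg group: the space $W_1(\bh)$ is universal (see Proposition \ref{prop:main}). The Euclidean question is not treated here. From $\bh$ the conclusion passes to all non-abelian Carnot groups and to their discrete counterparts (see Proposition \ref{prop:groups}). The subspaces that we construct are complemented, and this determines the spaces of Lipschitz functions on all these groups up to isomorphism (see Proposition \ref{prop:iso}).

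The idea of the proof is as follows. Any finite metric space can be drawn in $\bh$ with finitely many $X$-lines and $Y$-lines, in such a way that its metric is recovered if motion along these lines costs nothing. To remove the cost of the $X$-lines, we superpose copies of the drawing at $J$ widely separated scales, all using the same $X$-lines. The flows along these lines add in squares, so that they cost about $\sqrt J$. The remaining cost, and the lower bound given by a test function, are about $J$.

We must then be able to repeat this for the $Y$-lines. The obstacle is that a $Y$-line of a small copy runs through the large copies, where the test function is far from constant. We therefore require only that the test function be almost constant along the lines in a weighted $L^2$ sense. We compress the small copies much more in the direction $Y$ than in the direction $X$, so that their $Y$-lines need only negligible weight. A further obstacle is that a translation along a horizontal line shears the neighbouring lines. We compensate for this by stacking copies along the centre of $\bh$.

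Three ingredients have well-known precedents. Drawing a finite metric space with curves along which transport is cheap is the idea of \cite{ANN}, where the curves are cheap because the exponent of the cost exceeds one. Repeated substitution of small copies is familiar from Laakso's spaces \cite{Laa}. Refining a test function only where its slope is still small goes back to Ajtai, Koml\'os, and Tusn\'ady \cite{AKT}.

\section{Statements of results}

\subsection{Universality over the Heisenberg group}\label{sub:s1}
The following is known about the local structure of $\cf(M)$ for spaces related to ours:
\begin{itemize}
\item The space $\cf(\br)=L^1(\br)$ has cotype $2$, whereas $\cf(\br^2)$ does not embed into $L^1$. The latter was proved by Naor and Schechtman \cite{NS}, building on work of Kislyakov.
\item For $p>1$, the $1/p$-snowflake of every finite metric space embeds almost isometrically into the $p$-Wasserstein space over $\br^3$ \cite[Theorem 1]{ANN}. These embeddings degenerate as $p\to1$.
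\item The transportation cost spaces of the diamond graphs have cotype $2$, by Dilworth, Kutzarova, Ostrovskii, and Speckhofer \cite{DKOS}. The same holds for the Laakso graphs \cite{LaaCot}. The Lipschitz-free space over any snowflaked metric space has finite cotype \cite{Snow}.
\item For every Carnot group $G$, the space $\cf(G)$ has Pe\l czy\'nski's property (V$^*$), by Aliaga, Perneck\'a, and Quero \cite[Theorem D]{APQ}. In particular, it does not contain $c_0$.
\end{itemize}
Our main result shows that the last of these facts has no finite-dimensional counterpart.

\begin{proposition}[Universality over the Heisenberg group]\label{prop:main}
Let $\eps>0$.
\begin{enumerate}[label=(\roman*)]
\item Every finite-dimensional normed space $E$ is a $(1+\eps)$-factor of $\cf(\bh)$. The embedding $T:E\to\cf(\bh)$ can be chosen to take finitely supported values. In particular, $\cf(\bh)$ has no finite cotype.
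\item Every finite metric space embeds into $W_1(\bh)$ with distortion at most $1+\eps$.
\end{enumerate}
\end{proposition}

\begin{remark}
By translation and dilation, $\bh$ can be replaced by any subset with non-empty interior. Applying (ii) to expanders, we also see that $W_1(\bh)$ has no coarse embedding into a Hilbert space.
\end{remark}

\subsection{Carnot groups and nilpotent groups}
A Carnot group of step three or more need not contain a Heisenberg subgroup generated by horizontal directions. It does have a quotient that contains one, and this suffices.

\begin{proposition}[Universality over nilpotent groups]\label{prop:groups}
Let $G$ be a non-abelian Carnot group, or a finitely generated virtually nilpotent group that is not virtually abelian.
\begin{enumerate}[label=(\roman*)]
\item There is $C<\infty$ such that every finite-dimensional normed space is a $C$-factor of $\cf(G)$. In particular, $\cf(G)$ has no finite cotype.
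\item For every $\eps>0$, every finite metric space embeds into $W_1(G)$ with distortion at most $1+\eps$.
\end{enumerate}
\end{proposition}

\subsection{Isomorphic classification}
The study of the isomorphism types of $\Lip_0(G)$ for these groups was started by Candido, C\'uth, and Doucha \cite{CCD}. Two earlier results are relevant:
\begin{itemize}
\item If $\Gamma$ is a finitely generated torsion-free nilpotent group whose Mal'cev closure $G$ is a Carnot group, then $\Lip_0(\Gamma)$ is isomorphic to $\Lip_0(G)$ \cite{CCD}.
\item The space $\cf(M)$ has the bounded approximation property for every doubling space $M$, by Lancien and Perneck\'a \cite{LP}.
\end{itemize}
The first result compares two groups with the same large-scale geometry. We find that, in the non-abelian case, the isomorphism type does not depend on the group at all.

\begin{proposition}[Isomorphic classification]\label{prop:iso}
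Let $G$ be as in Proposition \ref{prop:groups}.
\begin{enumerate}[label=(\roman*)]
\item The space $\Lip_0(G)$ is isomorphic to $C_1^*$. It contains a complemented copy of the dual of every separable Banach space, and it fails the approximation property.
\item If $G$ is finitely generated, then $\cf(G)$ is isomorphic to $C_1$.
\end{enumerate}
\end{proposition}

\section{Preliminaries}

\subsection{Lipschitz-free spaces}
We use the following standard facts (see \cite{GK}). If $A\subseteq M$, then $\cf(A)\subseteq\cf(M)$ isometrically. A Lipschitz map $\Phi$ from $M$ to a Banach space induces an operator $\mu\mapsto\int\Phi\dd\mu$ on $\cf(M)$, of norm $\Lip(\Phi)$. If $M$ is finite, then the unit ball of $\cf(M)$ is the absolutely convex hull of the \emph{molecules} $(\delta_{i'}-\delta_{i})/d(i,i')$. The $W_1$-distance between finitely supported probability measures is the norm of their difference in $\cf(M)$.

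\begin{proposition}[Known structural results]\label{prop:known}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item\label{k:gk} \textup{(Godefroy and Kalton \cite[Theorem 3.1]{GK})} For every separable Banach space $E$, the barycentre map $\cf(E)\to E$ has a linear isometric right inverse.
\item\label{k:ln} \textup{(Lee and Naor \cite{LN}; see also \cite{LP,CCD})} If $M$ is doubling, then the spaces $\cf(A)$, $A\subseteq M$, are uniformly complemented in $\cf(M)$.
\item\label{k:kal} \textup{(Kalton \cite[Section 4]{Kal})} The space $\cf(M)$ is isomorphic to a complemented subspace of $(\sum_{k\in\mathbb Z}\cf(M_k))_{\ell_1}$, where $M_k$ is the ball of radius $2^k$ about the base point.
\item\label{k:ccd} \textup{(\cite[Key Lemma]{CCD})} If the sets $A_n\subseteq M$ increase and have dense union, then $\Lip_0(M)$ is isomorphic to a complemented subspace of $(\sum_n\Lip_0(A_n))_{\ell_\infty}$.
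\item\label{k:joh} \textup{(Johnson \cite{Joh})} The dual of every separable Banach space is isomorphic to a complemented subspace of $C_1^*$.
\end{enumerate}
\end{proposition}

\subsection{Horizontal lines, chains, and energies}\label{sub:chains}
In this subsection and the next, $E$ is a finite-dimensional normed space. We fix a Euclidean norm $\abs{\,\cdot\,}\geq\norm{\,\cdot\,}$ on it. A \emph{test function} is a smooth compactly supported map $\Phi:\bh\to E$. Supremum norms are taken with respect to $\norm{\,\cdot\,}$.

The \emph{$X$-lines} and the \emph{$Y$-lines} are the unit-speed horizontal curves
$$
L(t)=(t,y_0,z_0)\quad\text{and}\quad L(t)=(x_0,t,z_0+x_0t),
$$
respectively. We identify an $X$-line with the point $(y_0,z_0)\in\br^2$. A $Y$-line lies in the plane $\{x=x_0\}$, and its projection to the $(y,z)$-plane has slope $x_0$. An $X$-line is \emph{rational} if $y_0$ is rational, and a $Y$-line is rational if $x_0$ is.

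A \emph{chain} $c$ assigns to each line $L$ a compactly supported real step function $c_L$, which is zero for all but finitely many lines. It is an $X$-chain or a $Y$-chain if it uses only lines of that kind. Its \emph{boundary} is the finitely supported measure $\partial c$, and its \emph{mass} is the number $\mass(c)$, given by
$$
\int f\dd(\partial c)=\sum_L\int c_L\,(f\circ L)'\dd t,\qquad \mass(c):=\sum_L\int\abs{c_L}\dd t.
$$
Thus $\norm{\partial c}_{\cf(\bh)}\leq\mass(c)$.

An \emph{$X$-weight} is a finitely supported non-negative measure $w$ on the rational $X$-lines, and $Y$-weights are defined likewise. The total mass of $w$ is denoted by $\abs w$. We define the energies
$$
\ce_w(c):=\sum_L\frac1{w(L)}\int c_L^2\dd t,\qquad
\cd_w(\Phi):=\sum_L w(L)\int\abs{(\Phi\circ L)'}^2\dd t,
$$
with $0/0:=0$. The product $\ce_w(c)\cd_w(\Phi)$ is unchanged when $w$ is multiplied by a positive constant. The energy $\ce_w(c)$ decreases as $w$ increases. By the Cauchy--Schwarz inequality,
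\begin{equation}\label{eq:convex}
\ce_{\sum_i\alpha_iw_i}\Big(\sum_i\alpha_ic_i\Big)\leq\sum_i\alpha_i\,\ce_{w_i}(c_i)\quad\text{for }\alpha_i>0.
\end{equation}

Let $r,s$ be positive rationals. A \emph{map of type $(r,s)$} is the automorphism $(x,y,z)\mapsto(rx,sy,rsz)$ followed by a left translation by an element whose first two coordinates are rational. Such a map $g$ permutes the rational lines of each kind. It multiplies lengths by $r$ on $X$-lines and by $s$ on $Y$-lines. We push chains forward without changing their values, so that $\partial g_\#c=g_\#\partial c$. For an $X$-chain $c$ and an $X$-weight $w$, we have
\begin{equation}\label{eq:scaling}
\begin{aligned}
\mass(g_\#c)&=r\,\mass(c), & X(\Phi\circ g^{-1})&=r^{-1}(X\Phi)\circ g^{-1},\\
\ce_{g_\#w}(g_\#c)&=r\,\ce_w(c), & \cd_{g_\#w}(\Phi\circ g^{-1})&=r^{-1}\cd_w(\Phi).
\end{aligned}
\end{equation}
The same formulas hold with $Y$ and $s$ in place of $X$ and $r$.

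Finally, the isometric automorphism
\begin{equation}\label{eq:swap}
(x,y,z)\mapsto(y,x,xy-z)
\end{equation}
interchanges $X$ with $Y$, and rational $X$-lines with rational $Y$-lines.

\subsection{Flattening a test function near lines}

\begin{lemma}[Flattening]\label{lem:flat}
Let $\Phi$ be a test function supported in $\{0<x<\Lambda\}$. Let $w$ be an $X$-weight, $v$ a $Y$-weight, and $\eta>0$. Then there are $\delta>0$ and a test function $F$ supported in $\{0<x<\Lambda\}$ such that
$$
F(x,\omega+\zeta)=\Phi(x,\omega)\quad\text{for }x\in\br,\ \omega\in\supp w,\ \abs\zeta<\delta,
$$
and
\begin{align*}
\norm{F-\Phi}_\infty&\leq\eta, & \norm{XF}_\infty&\leq\norm{X\Phi}_\infty+\eta,\\
\cd_v(F)&\leq\cd_v(\Phi)+\eta, & \norm{YF}_\infty&\leq\norm{Y\Phi}_\infty+\eta.
\end{align*}
\end{lemma}
\begin{proof}
Put $\varrho:=(y^4+(z-xy)^2)^{1/4}$. Since $X(z-xy)=-y$ and $Y(z-xy)=0$, we have $\abs{X\varrho},\abs{Y\varrho}\leq1$ off the $x$-axis. For $\omega\in\supp w$, let $\varrho_\omega$ be the left translate of $\varrho$ by $(0,\omega)$, and put $\phi_\omega(x):=\Phi(x,\omega)$. Since $\Phi$ is smooth and compactly supported, $\abs{\Phi-\phi_\omega}\leq C\varrho_\omega$ on $\{\varrho_\omega\leq1\}$.

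Fix a smooth $\psi:\br\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For small $t>0$, put $\chi_\omega:=\psi(\log\varrho_\omega/\log t)$, with the value $1$ on the line $\omega$. This function is smooth, equals $1$ on $\{\varrho_\omega\leq t^2\}$, vanishes on $\{\varrho_\omega\geq t\}$, and satisfies
$$
\abs{X\chi_\omega}+\abs{Y\chi_\omega}\leq\frac{C}{\varrho_\omega\abs{\log t}}.
$$
For small $t$, the functions $\chi_\omega$ have disjoint supports within $\{0\leq x\leq\Lambda\}$. Define $F:=\Phi+\sum_\omega\chi_\omega(\phi_\omega-\Phi)$ and $\chi:=\sum_\omega\chi_\omega$. Then $F$ is supported in a compact set independent of $t$, and $F=\phi_\omega$ near the line $\omega$. As $t\to0$, we have, uniformly,
$$
F=\Phi+o(1),\quad XF=(1-\chi)X\Phi+\sum_\omega\chi_\omega\phi_\omega'+o(1),\quad YF=(1-\chi)Y\Phi+o(1).
$$
The assertions follow for small $t$.
\end{proof}

\subsection{Lifting from a quotient}

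\begin{lemma}[Lifting through the top layer]\label{lem:lift}
Let $G$ be a Carnot group of step $m\geq2$, and let $N$ be the exponential of its top layer. For every finite $A\subseteq G/N$ there is a finite $\hat A\subseteq G$ such that $\cf(A)$ is a $2$-factor of $\cf(\hat A)$.
\end{lemma}
\begin{proof}
The quotient $G/N$ is a Carnot group of step $m-1$. The projection $\pi$ is $1$-Lipschitz, and horizontal curves lift without change of length. Choose a lift $\hat p$ of each $p\in A$. For each ordered pair $p\neq p'$, choose $n_{pp'}\in N$ with $d(\hat p,n_{pp'}\hat p')=d(p,p')$.

For an integer $k$, let $\lambda$ be the convolution of the measures $\frac1k\sum_{i=0}^{k-1}\delta_{n_{pp'}^i}$ over all pairs. Define $V\delta_p:=\lambda*\delta_{\hat p}$, and let $\hat A$ be the union of the supports of these measures. Then $\pi(\hat A)=A$ and $\pi_\#V=I$.

Left convolution with a probability measure is a contraction of $\cf(G)$, and $N$ is central. Writing $n=n_{pp'}$ and telescoping in the corresponding factor of $\lambda$, we get
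$$
\norm{V(\delta_p-\delta_{p'})}\leq d(p,p')+\norm{\lambda*(\delta_{n\hat p'}-\delta_{\hat p'})}\leq d(p,p')+\frac{d(1,n^k)}{k}.
$$
By dilation, $d(1,n^k)=k^{1/m}d(1,n)$. Hence $\norm V\leq2$ for large $k$.
\end{proof}

\section{Proofs of results}

\subsection{Universality over the Heisenberg group}
We first treat $E=\cf(M)$, where $M=\{1,\dots,n\}$ is a finite metric space with $n\geq2$. Let $S$ be the set of molecules $(\delta_{i'}-\delta_i)/d(i,i')$ with $i<i'$.

A \emph{scheme} $\cs=(T,\Phi,q,a,b,w,v)$ consists of:
\begin{itemize}
\item a linear map $T:E\to\cf(\bh)$ and a test function $\Phi:\bh\to E$;
\item for each $e\in S$, a chain $q^e$, an $X$-chain $a^e$, and a $Y$-chain $b^e$ such that
$$
Te=\partial(q^e+a^e+b^e);
$$
\item an $X$-weight $w$ and a $Y$-weight $v$ for which
$$
\ce_w(a):=\sum_{e\in S}\ce_w(a^e)\quad\text{and}\quad\ce_v(b):=\sum_{e\in S}\ce_v(b^e)
$$
are finite.
\end{itemize}
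We write $\mass(q):=\max_e\mass(q^e)$, and we associate with the scheme the operator
$$
B:E\to E,\qquad Be:=\int\Phi\dd(Te).
$$
A scheme can be transported by any of the maps in Subsection \ref{sub:chains}, and this does not change $B$.

Our aim is a scheme with $a=b=0$ in which $\mass(q)$ and $\Lip(\Phi)$ are close to $1$ and $B$ is close to $I$. The first lemma provides a starting point. The second lemma, applied twice, removes $a$ and $b$.

\begin{lemma}[Drawing a finite metric space]\label{lem:draw}
For every $\eps\in(0,1)$ there is a scheme in which each $q^e$ is an $X$-chain, $B=I$, and
\begin{align*}
\mass(q)&\leq1+\eps, & \norm{X\Phi}_\infty&\leq1+\eps,\\
\ce_w(a)\cd_w(\Phi)&<\eps^5, & \ce_v(b)\cd_v(\Phi)&<\eps^5.
\end{align*}
\end{lemma}
\begin{proof}
Let $T$ be the push-forward under $i\mapsto(0,0,i)$, and let $L_i$ be the $X$-line through $(0,0,i)$. For each $e=(\delta_{i'}-\delta_i)/d(i,i')\in S$, choose rationals $\xi_e,\xi_e'$ with
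$$
d(i,i')<\xi'_e-\xi_e<(1+\eps)\,d(i,i'),
$$
in such a way that the intervals $[\xi_e,\xi_e']$ are at mutual distances greater than $\diam M$. Consider the $Y$-lines
$$
L_e(t):=(\xi_e,t,i+\xi_et),\qquad L'_e(t):=(\xi'_e,t,i'+\xi'_et).
$$
We give the label $i$ to $L_i$ and $L_e$, and the label $i'$ to $L'_e$. Let $w$ give weight one to each $L_i$, and let $v$ give weight one to each $L_e$ and $L'_e$.

At $t_e:=(i-i')/(\xi'_e-\xi_e)$, the points $L_e(t_e)$ and $L'_e(t_e)$ differ only in the $x$-coordinate. So we can travel from $(0,0,i)$ to $(0,0,i')$ along $L_i$, then $L_e$, then the $X$-segment from $L_e(t_e)$ to $L_e'(t_e)$, then $L'_e$, and then $L_{i'}$. Give this path the multiplicity $1/d(i,i')$. Let $q^e$ be its middle segment, $a^e$ its part on $L_i$ and $L_{i'}$, and $b^e$ its part on $L_e$ and $L'_e$. Then $Te=\partial(q^e+a^e+b^e)$ and $\mass(q)\leq1+\eps$.

Put $\iota(i):=\delta_i-\delta_1\in E$. By the spacing of the points $\xi_e,\xi'_e$, there is a bounded smooth $h:\br\to E$ with $\norm{h'}_\infty\leq1$ such that $h(\xi_e)=\iota(i)$ and $h(\xi_e')=\iota(i')$ for every $e$ as above. The projection of a line with label $i$ to the $(y,z)$-plane meets $\{y=0\}$ only at $(0,i)$. Hence we can choose smooth $\psi_i:\br^2\to[0,1]$ with disjoint supports such that $\psi_i(0,i)=1$ and $\psi_i$ vanishes on the projections of all lines with other labels. The bounded smooth map
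$$
\Phi_0(x,y,z):=h(x)+\sum_i\psi_i(y,z)\big(\iota(i)-h(x)\big)
$$
satisfies $\norm{X\Phi_0}_\infty\leq1$, and it equals $\iota(i)$ on every line with label $i$.

Let $\chi:\br^3\to[0,1]$ be smooth, compactly supported, and equal to $1$ near the origin. Put $\Phi:=\chi(x/R,y/R,z/R)\Phi_0$. For large $R$ we have $B=I$ and $\norm{X\Phi}_\infty\leq1+O(1/R)$. Along each labelled line, the derivative of $\Phi$ is $O(1/R)$ and vanishes outside an interval of length $O(R)$. Thus $\cd_w(\Phi)+\cd_v(\Phi)=O(1/R)$. The chains do not depend on $R$, so it suffices to take $R$ large.
\end{proof}

\begin{lemma}[Removing the cost of the $X$-lines]\label{lem:remove}
Let $\eps\in(0,1)$, and let $\cs$ be a scheme with $\ce_w(a)\cd_w(\Phi)<\eps^5$. Assume one of the following:
\begin{enumerate}[label=\textup{(\Roman*)}]
\item each $q^e$ is an $X$-chain, and $\ce_v(b)\cd_v(\Phi)<\eps^5$;
\item $b=0$ and $v=0$.
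\end{enumerate}
Then there is a scheme $\cs'$ that satisfies the same one of these two assumptions, has $a'=0$ and $w'=0$, and obeys
$$
\mass(q')\leq\mass(q)+\eps,\quad\norm{X\Phi'}_\infty\leq\norm{X\Phi}_\infty+2\eps,\quad\norm{B'-B}\leq\eps(\norm B+1).
$$
In case \textup{(II)}, we also have $\norm{Y\Phi'}_\infty\leq\norm{Y\Phi}_\infty+\eps$.
\end{lemma}

\begin{proof}
If $w=0$, then $a=0$ and we take $\cs'=\cs$. Otherwise we normalize $\abs w=1$.

\medskip\noindent\emph{Step 1: Parameters.}
We translate the scheme by $(x_1,0,0)$ with a large integer $x_1$. We can then fix an integer $\ell$ so large that:
\begin{itemize}
\item $\Phi$ and all the chains are supported in $(0,\ell)\times(-\ell/2,\ell/2)^2$;
\item $\supp w\subseteq(-\ell/2,\ell/2)^2$;
\item every $L\in\supp v$ lies in $\{0<x<\ell\}$, and
\begin{equation}\label{eq:miss}
\big(L+(0,0,k\ell)\big)\cap\supp\Phi=\emptyset\quad\text{for all integers }k\neq0.
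\end{equation}
\end{itemize}
The last requirement can be met because the $z$-coordinate of $L$ is bounded over the $y$-range of $\supp\Phi$.

By hypothesis, there is a rational $\kappa>0$ with $\ce_w(a)<\eps^2\kappa$ and $\kappa\,\cd_w(\Phi)<\eps^3$. Choose an integer $\Lambda\geq\ell$ such that $J:=\kappa\Lambda$ is an integer and $n_\nu:=\Lambda y_\nu/\ell$ is an integer for every $\nu=(y_\nu,z_\nu)\in\supp w$. This is where the rationality of the lines is used. We have
\begin{equation}\label{eq:J}
\Lambda\,\ce_w(a)<\eps^2J,\qquad J\,\cd_w(\Phi)<\eps^3\Lambda.
\end{equation}
Put $n_0:=\max_\nu\abs{n_\nu}$ and $Q:=(0,\Lambda)\times(-\ell/2,\ell/2)^2$.

\medskip\noindent\emph{Step 2: The inductive claim.}
We claim that for each $j=0,\dots,J$ and each $\eta>0$ there is a scheme $\cs_j$ with the following properties. We have $\abs{w_j}=1$, and $\Phi_j$ and $a_j$ are supported in $\{0<x<\Lambda\}$. In case (I) each $q_j^e$ is an $X$-chain, and in case (II) we have $b_j=0$ and $v_j=0$. Moreover,
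\begin{gather}
\mass(q_j)\leq j\,\mass(q),\quad\ce_{w_j}(a_j)\leq j\,\ce_w(a),\quad\ce_{v_j}(b_j)\leq j\,\ce_v(b),\label{eq:i1}\\
\norm{X\Phi_j}_\infty\leq\norm{X\Phi}_\infty+\eps+\eta,\quad\text{and in case (II)}\quad\norm{Y\Phi_j}_\infty\leq\norm{Y\Phi}_\infty+\eta,\label{eq:i2}\\
\cd_{w_j}(\Phi_j)\leq j\,\cd_w(\Phi)+\eta,\qquad\cd_{v_j}(\Phi_j)\leq j\,\cd_v(\Phi)+\eta,\label{eq:i3}\\
\norm{B_j-jB}\leq j\eps\norm B+\eta.\label{eq:i4}
\end{gather}

The claim implies the lemma. Indeed, define
$$
T':=\frac{T_J}J,\quad\Phi':=\Phi_J,\quad q':=\frac{q_J+a_J}J,\quad b':=\frac{b_J}J,\quad v':=v_J.
$$
By the Cauchy--Schwarz inequality, \eqref{eq:i1}, and \eqref{eq:J},
$$
\mass(a_J^e)\leq\big(\Lambda\,\ce_{w_J}(a_J)\big)^{1/2}\leq\big(\Lambda J\,\ce_w(a)\big)^{1/2}\leq\eps J.
$$
Also $\ce_{v'}(b')\cd_{v'}(\Phi')\leq\ce_v(b)(\cd_v(\Phi)+\eta)$ and $B'=B_J/J$. All the conclusions follow when $\eta$ is small.

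For $j=0$, let $w_0$ be the unit weight on the $x$-axis, and let all the other data be zero. Suppose now that the claim holds for some $j<J$. Fix $\eta$ so small that
\begin{equation}\label{eq:eta}
J\,\cd_w(\Phi)+\eta<\eps^3\Lambda.
\end{equation}
We apply the claim with $\eta/2$, and then Lemma \ref{lem:flat} with a sufficiently small error. This gives a scheme $\cs_j$ that satisfies the claim with $\eta$, and a number $\delta>0$, such that
\begin{equation}\label{eq:flat}
\Phi_j(x,\omega+\zeta)=\Phi_j(x,\omega)=:\phi_\omega(x)\quad\text{for }\omega\in\supp w_j,\ \abs\zeta<\delta.
\end{equation}
We may assume that the discs of radius $\delta$ about the points of $\supp w_j$ are disjoint.

We shall construct $\cs_{j+1}$, depending on a large integer $P$, so that it satisfies the claim with $\eta+o(1)$ in place of $\eta$. This suffices, since $\eta$ is arbitrarily small. Below, $O(\cdot)$ and $o(\cdot)$ refer to $P\to\infty$, with $\cs$ and $\cs_j$ fixed.

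\medskip\noindent\emph{Step 3: The cells.}
Put
$$
r:=P^{-1},\qquad s:=\begin{cases}P^{-3}&\text{in case (I)},\\P^{-1}&\text{in case (II)},\end{cases}\qquad K:=\lceil P^{3/2}\rceil,\qquad N:=2(K+n_0P)+1.
$$
For $\omega\in\supp w_j$ and integers $0\leq p<P$ and $\abs k\leq K$, define $g=g_{\omega,p,k}$ by
$$
g(x,y,z):=\Big(r(x+p\Lambda),\ \omega+\big(sy,\ rs(z+k\ell+p\Lambda y)\big)\Big).
$$
This is the left translation by $(p\Lambda,0,k\ell)$, followed by $(x,y,z)\mapsto(rx,sy,rsz)$, followed by the left translation by $(0,\omega)$. It is therefore a map of type $(r,s)$. We give it the coefficient $\alpha_g:=w_j(\omega)/N$. Then
\begin{equation}\label{eq:alpha}
\sum_{\omega,k}\alpha_{g_{\omega,p,k}}=\frac{2K+1}N=1-o(1)\leq1\quad\text{for each }p,\qquad\sum_g\alpha_g\leq P.
\end{equation}

The \emph{cell} $g(Q)$ has its $x$-coordinates in $I_p:=(rp\Lambda,r(p+1)\Lambda)$. Its $(y,z)$-coordinates are within $O(s\sqrt P)=o(1)$ of $\omega$. For large $P$, the cells are thus contained in the region where \eqref{eq:flat} holds. They are pairwise disjoint: different $\omega$ give different discs, different $p$ give disjoint intervals, and different $k$ give disjoint vertical translates.

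For $\nu\in\supp w$, the map $g_{\omega,p,k}$ sends the $X$-line $\nu$ to the $X$-line $\omega+\zeta_{\nu,k+pn_\nu}$, where
$$
\zeta_{\nu,l}:=\big(sy_\nu,\ rs(z_\nu+l\ell)\big).
$$
Thus the shear only shifts the index $l$. Define the probability measures
$$
u:=\frac1N\sum_\nu\sum_{\abs l\leq K+n_0P}w(\nu)\,\delta_{\zeta_{\nu,l}},\qquad w_{j+1}:=w_j*u
$$
on $\br^2$. The support of $u$ is within $o(1)$ of the origin, and
\begin{equation}\label{eq:share}
\sum_{\omega,k}\alpha_{g_{\omega,p,k}}\,(g_{\omega,p,k})_\#w\leq w_{j+1}\quad\text{for each }p.
\end{equation}

\medskip\noindent\emph{Step 4: The new chains.}
Let $\tau_\zeta$ be the left translation by $(0,\zeta)$, which is the Euclidean translation by this vector. For measures, chains, and weights, we write
$$
\ca:=\sum_\zeta u(\zeta)\,(\tau_\zeta)_\#,\qquad\crr:=\sum_g\alpha_g\,g_\#.
$$
Both operations commute with $\partial$, and $\ca w_j=w_{j+1}$. With a sign $\sigma=\pm1$ to be chosen, define
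\begin{gather*}
T_{j+1}:=\ca T_j+\sigma\crr T,\qquad q_{j+1}:=\ca q_j+\sigma\crr q,\qquad a_{j+1}:=\ca a_j+\sigma\crr a,\\
b_{j+1}:=\ca b_j+\sigma\crr b,\qquad v_{j+1}:=\ca v_j+Ps\,\crr v.
\end{gather*}

In both cases each $g$ multiplies the mass of $q^e$ by $r$, because either $q^e$ is an $X$-chain or $s=r$. By \eqref{eq:alpha}, it follows that $\mass(q_{j+1})\leq\mass(q_j)+\mass(q)$. By \eqref{eq:convex}, \eqref{eq:scaling}, and \eqref{eq:alpha},
$$
\ce_{v_{j+1}}(b_{j+1})\leq\ce_{v_j}(b_j)+\frac1{Ps}\sum_g\alpha_g\,s\,\ce_v(b)\leq\ce_{v_j}(b_j)+\ce_v(b).
$$

Next, \eqref{eq:convex} gives $\ce_{w_{j+1}}(\ca a_j)\leq\ce_{w_j}(a_j)$. The parts of $\crr a$ with different $p$ have disjoint $x$-ranges, so their energies add. By \eqref{eq:share}, \eqref{eq:convex}, \eqref{eq:scaling}, and \eqref{eq:alpha}, each part has energy at most $r\,\ce_w(a)$. Hence $\ce_{w_{j+1}}(\crr a)\leq\ce_w(a)$. By the parallelogram law, we can choose $\sigma$ so that
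$$
\ce_{w_{j+1}}(a_{j+1})\leq\ce_{w_j}(a_j)+\ce_w(a).
$$
One sign serves all $e\in S$, since the energy is summed over $S$. This proves \eqref{eq:i1} for $j+1$.

\medskip\noindent\emph{Step 5: The new test function.}
Let $Z\subseteq\br$ be the finite set consisting of the $x$-coordinates of the lines in $\supp v_j$, and of the slopes $(z'-z)/(y'-y)$ of all pairs $(y,z),(y',z')\in\supp w_j$ with $y\neq y'$. We call $g_{\omega,p,k}$ \emph{active} if
$$
\sup_{I_p}\abs{\phi'_\omega}\leq\eps\quad\text{and}\quad\operatorname{dist}(I_p,Z)\geq r.
$$
Define
$$
\Psi:=r\sum_{g\text{ active}}\Phi\circ g^{-1},\qquad\Phi_{j+1}:=\Phi_j+\sigma\Psi.
$$
The terms of $\Psi$ are compactly supported in disjoint cells, so $\norm\Psi_\infty=O(r)$. On an active cell, \eqref{eq:flat} and \eqref{eq:scaling} give
$$
X\Phi_{j+1}=\phi_\omega'+\sigma\,(X\Phi)\circ g^{-1},\qquad Y\Phi_{j+1}=\sigma\,\frac rs\,(Y\Phi)\circ g^{-1}.
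$$
Elsewhere the derivatives are those of $\Phi_j$. This proves \eqref{eq:i2} for $j+1$.

Most cells are active. The second condition excludes $O(1)$ values of $p$. The first excludes at most $\eps^{-2}\sum_p\sup_{I_p}\abs{\phi'_\omega}^2$ values for each $\omega$. By the convergence of Riemann sums,
$$
\theta:=r\sum_{g\text{ active}}\alpha_g\geq1-\frac{\cd_{w_j}(\Phi_j)}{\eps^2\Lambda}-o(1).
$$
In view of \eqref{eq:i3}, \eqref{eq:eta}, and \eqref{eq:alpha}, for large $P$ we obtain
\begin{equation}\label{eq:theta}
1-\eps\leq\theta\leq1.
\end{equation}

\medskip\noindent\emph{Step 6: The energy along the $X$-lines.}
Consider the line $\omega+\zeta_{\nu,l}$. On it, $\Phi_j=\phi_\omega$. Since $\abs{z_\nu}<\ell/2$, the line meets the cell of $g_{\omega,p,k}$ only if $k=l-pn_\nu$. So on each interval $I_p$, the restriction $\psi$ of $\Psi$ to the line is either zero or $r\,\Phi(x/r-p\Lambda,\nu)$. Therefore
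$$
\int\abs{\psi'}^2\dd x\leq Pr\int\abs{\partial_x\Phi(x,\nu)}^2\dd x,\qquad
\int\langle\phi'_\omega,\psi'\rangle\dd x=-\int\langle\phi''_\omega,\psi\rangle\dd x=O(r).
$$
Here $Pr=1$. Summing with the weights $w_j(\omega)w(\nu)/N$, we get
$$
\cd_{w_{j+1}}(\Phi_{j+1})\leq\cd_{w_j}(\Phi_j)+\cd_w(\Phi)+o(1).
$$

\medskip\noindent\emph{Step 7: The energy along the $Y$-lines.}
This step is needed only in case (I), where $s=P^{-3}$. The lines of $\ca v_j$ have their $x$-coordinates in $Z$, so $\Psi$ vanishes on them. They are translates by $o(1)$ of the lines of $v_j$. Since $\Phi_j$ is a test function,
\begin{equation}\label{eq:old}
\cd_{\ca v_j}(\Phi_{j+1})=\cd_{v_j}(\Phi_j)+o(1).
\end{equation}

Now let $L\in\supp v$ and $g=g_{\omega,p,k}$. We show that, on the line $gL$, the function $\Psi$ is either identically zero or equal to $r\,\Phi\circ g^{-1}$. The line has a constant $x$-coordinate $\xi\in I_p$, so only cells with the same $p$ matter. If $\operatorname{dist}(I_p,Z)<r$, then none of them is active. Assume therefore that $\operatorname{dist}(I_p,Z)\geq r$.

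The projection of $gL$ has slope $\xi$ and passes within $O(s\sqrt P)$ of $\omega=(y,z)$. If $gL$ met a cell belonging to $\omega'=(y',z')\neq\omega$, we would have
$$
\abs{z'-z-\xi(y'-y)}=O(s\sqrt P)=O(P^{-5/2}).
$$
This is impossible for large $P$. Indeed, the left-hand side is a fixed positive number if $y'=y$, and it is at least $\abs{y'-y}/P$ otherwise, by the definition of $Z$. For a cell with the same $\omega$ and $p$ but with $k'\neq k$, we have
$$
g_{\omega,p,k'}^{-1}(gL)=L+(0,0,(k-k')\ell),
$$
which misses $\supp\Phi$ by \eqref{eq:miss}. This proves the assertion about $\Psi$ on $gL$.

It follows from \eqref{eq:scaling} and \eqref{eq:alpha} that
$$
\cd_{Ps\crr v}(\Psi)\leq Ps\sum_g\alpha_g\,\frac{r^2}s\,\cd_v(\Phi)\leq\cd_v(\Phi).
$$
The weight $Ps\,\crr v$ has total mass at most $P^2s\abs v=\abs v/P$, and the integrals $\int\abs{(\Phi_j\circ L)'}^2\dd t$ are bounded uniformly over all $Y$-lines. Hence $\cd_{Ps\crr v}(\Phi_j)=o(1)$. By the triangle inequality in $L^2$ and \eqref{eq:old},
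$$
\cd_{v_{j+1}}(\Phi_{j+1})\leq\cd_{v_j}(\Phi_j)+\cd_v(\Phi)+o(1).
$$
Together with Step 6, this proves \eqref{eq:i3} for $j+1$.

\medskip\noindent\emph{Step 8: The operator $B_{j+1}$.}
For $e\in S$, we expand
$$
B_{j+1}e=\int\Phi_j\dd(\ca T_je)+\sigma\int\Psi\dd(\ca T_je)+\sigma\int\Phi_j\dd(\crr Te)+\int\Psi\dd(\crr Te).
$$
The first term is $B_je+o(1)$ by continuity. The second is $O(r)$, because $\ca$ does not increase total variation. The fourth equals $\theta Be$, because $Te$ is supported in $Q$ and the cells are disjoint.

For the third term, we use \eqref{eq:flat}, Taylor's formula, and the fact that $Te$ has total mass zero:
\begin{align*}
\int\Phi_j\dd(\crr Te)&=\frac{2K+1}N\sum_\omega w_j(\omega)\sum_{p=0}^{P-1}\int\phi_\omega(rp\Lambda+rx)\dd(Te)\\
&=\frac{2K+1}N\Big(\int x\dd(Te)\Big)\sum_\omega w_j(\omega)\,r\sum_{p=0}^{P-1}\phi'_\omega(rp\Lambda)+O(r).
\end{align*}
The Riemann sum $r\sum_p\phi_\omega'(rp\Lambda)$ tends to $\Lambda^{-1}\int_0^\Lambda\phi'_\omega\dd x=0$, so this term is $o(1)$.

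Since $S$ spans $E$, we conclude that $B_{j+1}=B_j+\theta B+o(1)$. By \eqref{eq:theta}, this gives \eqref{eq:i4} for $j+1$ and closes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let first $E=\cf(M)$ with $M$ finite, and let $0<\eps<1/6$. We apply case (I) of Lemma \ref{lem:remove} to the scheme of Lemma \ref{lem:draw}. In the resulting scheme, $a=0$, $w=0$, each $q^e$ is an $X$-chain, and
$$
\mass(q)\leq1+2\eps,\quad\norm{X\Phi}_\infty\leq1+3\eps,\quad\norm{B-I}\leq2\eps,\quad\ce_v(b)\cd_v(\Phi)<\eps^5.
$$

We transport this scheme by the automorphism \eqref{eq:swap}. Now $b=0$, $v=0$, each $q^e$ is a $Y$-chain, $\norm{Y\Phi}_\infty\leq1+3\eps$, and $\ce_w(a)\cd_w(\Phi)<\eps^5$. Next we transport it by a map of type $(\lambda,1)$ with a large integer $\lambda$. By \eqref{eq:scaling}, this leaves $\mass(q)$, $\norm{Y\Phi}_\infty$, and $\ce_w(a)\cd_w(\Phi)$ unchanged, and it makes $\norm{X\Phi}_\infty\leq\eps$.

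Case (II) of Lemma \ref{lem:remove} now gives a scheme with $a=b=0$ and
$$
\mass(q)\leq1+3\eps,\quad\norm{X\Phi}_\infty\leq3\eps,\quad\norm{Y\Phi}_\infty\leq1+4\eps,\quad\norm{B-I}\leq6\eps.
$$
Since $Te=\partial q^e$ for all $e\in S$, we have $\norm T\leq1+3\eps$. Integration along horizontal curves gives $\Lip(\Phi)\leq1+7\eps$. The operator $U\mu:=B^{-1}\int\Phi\dd\mu$ satisfies $UT=I$, and
$$
\norm T\norm U\leq\frac{(1+3\eps)(1+7\eps)}{1-6\eps}.
$$
As $\eps$ is arbitrary, this proves (i) for $E=\cf(M)$.

Let now $E$ be any finite-dimensional normed space. Let $V:E\to\cf(E)$ be the isometric right inverse of the barycentre map $\beta$ from Proposition \ref{prop:known}\ref{k:gk}. Approximating the images of a basis by finitely supported measures, we find a finite $M\subseteq E$ and a linear $V':E\to\cf(M)$ with $\norm{V'-V}\leq\eps$. Then $\norm{\beta V'-I}\leq\eps$, so $E$ is a $\frac{1+\eps}{1-\eps}$-factor of $\cf(M)$. Composing the two factorizations proves (i). The choice $E=\ell_\infty^n$ rules out finite cotype.

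For (ii), let $M=\{1,\dots,n\}$, and let $T:\cf(M)\to\cf(\bh)$ be given by (i). Put $\mu_i:=T(\delta_i-\delta_1)$ and $\mu:=\sum_i\abs{\mu_i}$. The measures
\begin{equation}\label{eq:prob}
\frac{\mu+\mu_i}{\mu(\bh)},\qquad i\in M,
\end{equation}
are probability measures. Their $W_1$-distances are $\norm{T(\delta_i-\delta_{i'})}/\mu(\bh)$, which proves (ii).
\end{proof}

\subsection{Carnot groups and nilpotent groups}
Let us say that a metric space $M$ has \emph{property} (U) if there is $C<\infty$ such that every finite-dimensional normed space is a $C$-factor of $\cf(A)$ for some finite $A\subseteq M$. By Proposition \ref{prop:main}, the group $\bh$ has property (U). The property passes from $M$ to any space into which the finite subsets of $M$ embed with uniformly bounded distortion.

\begin{proof}[Proof of Proposition \ref{prop:groups}]
We first show that $G$ has property (U).

Suppose that $G$ is a Carnot group of step two. Two horizontal vectors with non-zero bracket define an injective homomorphism $\bh\to G$ that commutes with dilations. By homogeneity and the compactness of the unit sphere, it is bi-Lipschitz. Hence $G$ has property (U). Lemma \ref{lem:lift} and induction on the step extend this to all non-abelian Carnot groups.

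Suppose next that $G$ is finitely generated and virtually nilpotent. By Pansu's theorem \cite{Pan}, the balls of radius $R\geq1$ have cardinality comparable to a power of $R$, so $G$ is doubling. By the same theorem, the spaces $(G,d/n)$ converge in the pointed Gromov--Hausdorff sense to a Carnot group $G_\infty$, with a metric bi-Lipschitz equivalent to ours. The Lie algebra of $G_\infty$ is the graded algebra associated with the Mal'cev algebra of a torsion-free nilpotent subgroup of finite index. It is non-abelian, since $G$ is not virtually abelian. By the convergence, every finite subset of the limit embeds into $G$ with distortion at most $2$. Hence $G$ has property (U).

Carnot groups are doubling as well. Thus (i) follows in both cases from property (U) and Proposition \ref{prop:known}\ref{k:ln}.

By the Maurey--Pisier theorem \cite{MP}, a Banach space without finite cotype contains almost isometric copies of every $\ell_\infty^n$. Every finite metric space embeds isometrically into some $\ell_\infty^n$, and hence almost isometrically into $\cf(G)$. After a small perturbation, the images are finitely supported measures $\mu_i$. The construction \eqref{eq:prob} then gives (ii).
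\end{proof}

\subsection{Isomorphic classification}
Every $\ell_1$-sum of a sequence of finite-dimensional spaces is isomorphic to a complemented subspace of $C_1$. Moreover, $C_1$ is isometric to its own countable $\ell_1$-sum, and $C_1^*$ to its own countable $\ell_\infty$-sum. Pe\l czy\'nski's decomposition method therefore applies to both spaces: a Banach space is isomorphic to $C_1$, or to $C_1^*$, as soon as each of the two is isomorphic to a complemented subspace of the other.

\begin{proof}[Proof of Proposition \ref{prop:iso}]
We first find a complemented copy of $C_1=(\sum_nE_n)_{\ell_1}$ in $\cf(G)$. By property (U), there are finite sets $A_n\subseteq G$ such that $E_n$ is a $C$-factor of $\cf(A_n)$. Pick $p_n\in A_n$. Since $G$ is unbounded, we may translate the sets so that $R_n:=d(1,p_n)>0$ satisfies
$$
R_n\geq10\diam A_n\quad\text{and}\quad R_{n+1}\geq10R_n.
$$
Then $\operatorname{dist}(A_m,A_n)\geq\diam A_m+\diam A_n$ for $m\neq n$.

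Put $A:=\bigcup_nA_n$. Consider the map that sends $p\in A_n$ to the element $\delta_p-\delta_{p_n}$ of the $n$th summand of $(\sum_n\cf(A_n))_{\ell_1}$. It is $1$-Lipschitz on $A$, and the operator that it induces is a left inverse of the summation map $(\sum_n\cf(A_n))_{\ell_1}\to\cf(A)$. So $C_1$ is a $C$-factor of $\cf(A)$. By Proposition \ref{prop:known}\ref{k:ln}, the space $\cf(G)$ contains a complemented copy of $C_1$. By duality, $\Lip_0(G)$ contains a complemented copy of $C_1^*$.

For the reverse direction, apply Proposition \ref{prop:known}\ref{k:ccd} to an increasing sequence of finite sets with dense union in $G$. It shows that $\Lip_0(G)$ is isomorphic to a complemented subspace of $C_1^*$. Hence the two spaces are isomorphic. The other assertions in (i) follow from Proposition \ref{prop:known}\ref{k:joh} and from Enflo's separable reflexive space without the approximation property \cite{Enf}.

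If $G$ is finitely generated, then its balls are finite. By Proposition \ref{prop:known}\ref{k:kal}, the space $\cf(G)$ is isomorphic to a complemented subspace of $C_1$, and (ii) follows.
\end{proof}

\end{document}
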